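\documentclass[11pt]{article}
\usepackage{latexsym,amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\reals{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\proofend}{\hfill$\Box$\par\medskip}

\begin{document}

\title{Improving the Guth--Katz incidence bound when planes contain few lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guth and Katz proved that $m$ points and $n$ lines in $\reals^3$ have
$O(m^{1/2}n^{3/4}+m+n)$ incidences if every plane contains $O(1)$ of the lines. The main term is attained once $\Theta(\sqrt n)$ lines are allowed in a plane. Solomon and Zhang raised the problem of improving it for smaller values, and in particular for $O(1)$.

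We show that with $O(1)$ lines in every plane, the number of incidences is $o(m^{1/2}n^{3/4})$ in the whole range $n^{1/2}\ll m\ll n^{3/2}$. For integer points of polynomial size and $n^{1/2+\gamma}\le m\le n^{3/2-\gamma}$ we obtain a power saving: there are at most $m^{1/2}n^{3/4-\delta}$ incidences, even if $n^\delta$ lines are allowed in a plane.

Both proofs reduce the configuration modulo many primes. For arbitrary real points, this is made possible by showing that an extremal configuration contains large extremal parts that can be constructed with a ruler from boundedly many points.
\end{abstract}

\section{Introduction}

Given a set $P$ of $m$ points and a set $L$ of $n$ lines, we write $I(P,L)$ for the number of pairs $(p,\ell)\in P\times L$ with $p\in\ell$. In the plane, Szemer\'edi and Trotter~\cite{SzT} proved the sharp estimate $I(P,L)=O(m^{2/3}n^{2/3}+m+n)$. In space one can do better, as long as the lines do not concentrate in a plane.

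\begin{theorem}[Guth and Katz~\cite{GK2}]\label{th:gk}
If $P$ and $L$ lie in $\reals^3$ and every plane contains at most $s$ lines of $L$, then
$$I(P,L)=O\left(m^{1/2}n^{3/4}+m^{2/3}n^{1/3}s^{1/3}+m+n\right).$$
\end{theorem}

The first term is attained by integer grids, which have planes with about $\sqrt n$ lines. Solomon and Zhang~\cite{SZ} asked what happens for smaller $s$, and singled out the case $s=O(1)$. By projecting integer points from a quadric in $\reals^4$, they obtained $\Omega(m^{2/3}n^{1/2})$ incidences with $s=O(1)$. To our knowledge, Theorem~\ref{th:gk} has remained the best upper bound for every fixed $s\ge3$. We prove that its main term is never attained when $s$ is fixed.

\begin{theorem}\label{th:real}
For every $s\ge1$ and $\eps>0$ there is a constant $C$ with the following property. If $P$ is a set of $m$ points and $L$ is a set of $n$ lines in $\reals^3$, and every plane contains at most $s$ lines of $L$, then
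$$I(P,L)\le \eps\, m^{1/2}n^{3/4}+C(m+n).$$
\end{theorem}

Taking for $P$ the points incident to at least $r$ lines gives the following.

\begin{corollary}
For every $s\ge 1$ and $\eps>0$ there is a constant $C$ such that, for all $r\ge C$, any $n$ lines in $\reals^3$ with at most $s$ in a plane determine at most $\eps n^{3/2}/r^2+Cn/r$ points that are $r$-rich.
\end{corollary}

The grids mentioned above and the construction of~\cite{SZ} consist of integer points of polynomial size. For all such point sets we improve the exponent.

\begin{theorem}\label{th:int}
For all $A,\gamma>0$ there is $\delta>0$ such that the following holds for large $n$. Let $P$ be a set of $m$ points in $\Z^3\cap[-n^A,n^A]^3$, where $n^{1/2+\gamma}\le m\le n^{3/2-\gamma}$. Let $L$ be a set of $n$ lines with at most $n^\delta$ in any plane. Then
$$I(P,L)\le m^{1/2}n^{3/4-\delta}.$$
\end{theorem}

\noindent{\bf Remarks. (1)} The term $m^{1/2}n^{3/4}$ dominates $m+n$ exactly when $n^{1/2}\ll m\ll n^{3/2}$. So Theorem~\ref{th:real} improves Theorem~\ref{th:gk} wherever there is room to do so.

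\smallskip
\noindent{\bf (2)} We do not determine the correct exponent. Theorem~\ref{th:real} gives no rate of decay, and we do not compute the $\delta$ in Theorem~\ref{th:int}.

\paragraph{Proof techniques.}
Suppose that the Guth--Katz bound is attained, with $r$ lines through each point and $k$ points on each line. A polynomial partition then splits the points into sets of size about $r$, inside which a positive proportion of the pairs lie on lines of $L$. One such decomposition does not contradict $s=O(1)$. Our aim is to find many unrelated ones.

If the configuration can be reduced modulo a prime smaller than $k$, then each line meets few residue classes, while the joints theorem forces the total number of classes to be large. The two estimates match, so the classes are again extremal, and every prime gives a decomposition of its own (Section~\ref{sec:clusters}).

For Theorem~\ref{th:real}, the triangle removal lemma yields many triangles in each decomposition. Different primes yield different triangles, so some pair of lines has many transversals, and these are coplanar. The main work is to reduce a real configuration modulo small primes at all. We show that it contains arbitrarily large extremal parts generated by short ruler constructions from boundedly many points. This places them over one finitely generated ring (Section~\ref{sec:real}).

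The removal lemma is too weak for Theorem~\ref{th:int}. There we show instead that the differences of points in a dense set have few greatest common divisors. This gives additive structure to the set of directions at each point, and the many decompositions transport that structure along the lines (Section~\ref{sec:int}).

\paragraph{Projection to $\reals^3$.}
Both theorems hold in every fixed dimension $d\ge3$, with planes replaced by 2-flats. Lines with at most one point of $P$ contribute at most $n$ incidences and can be ignored. By the Schwartz--Zippel lemma, some linear map $\reals^d\to\reals^3$ with integer entries of size $O(m^4)$ preserves the affine independence of all subsets of $P$ of size at most four. Such a map identifies no two of the remaining lines, and creates no new coplanar sets of them.

\paragraph{Background.}
Bounds stronger than Theorem~\ref{th:gk} are known when the lines belong to a restricted algebraic family; see Sharir, Solomon and Zlydenko~\cite{SSZ} and Sharir and Solomon~\cite{SS}. We assume no such restriction. Following Lewko's Szemer\'edi--Trotter theorem over arbitrary fields~\cite{Lew}, Pham, Shen, Tran and Xue~\cite{PSTX} extended the Guth--Katz bound to other fields, with the same main term. A power saving over a Szemer\'edi--Trotter type bound was recently obtained for unit distances~\cite{OAI}.

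The closest earlier work is that of Solymosi~\cite{Sol}, who combined cell decompositions with the removal lemma to find complete subconfigurations in extremal planar arrangements; see also Suk and Zhou~\cite{SuZ}. His method adapts to give Theorem~\ref{th:real} for $s=2$, where a single triangle is already a contradiction. Katz and Silier~\cite{KS} described near-extremal planar configurations by $O(n^{1/3})$ parameters, which is in the spirit of our ruler constructions. The transfer of incidence configurations to finite fields appears in Vu, Wood and Wood~\cite{VWW}. Lemma~\ref{le:gcd} below uses the determinant method of Bombieri and Pila~\cite{BP} and Heath-Brown~\cite{HB}, and passes to an optimal subgraph in a way suggested by the GCD graphs of Koukoulopoulos and Maynard~\cite{KM}.

\section{Reductions and dense clusters}\label{sec:clusters}

Implied constants in this section are absolute. A \emph{flag} is a pair $(p,\ell)$ with $p\in\ell$. A \emph{system} is a finite nonempty set $\Omega$ of flags in $\reals^3$ such that no plane contains more than $s$ of its lines. We write $m$ and $n$ for the numbers of points and lines that occur in $\Omega$, and put
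$$r=|\Omega|/m,\qquad k=|\Omega|/n.$$
The system is \emph{uniform} if every point occurs in exactly $r$ flags. By Theorem~\ref{th:gk},
\begin{equation}\label{eq:gk}
|\Omega|\le A_0\left(m^{1/2}n^{3/4}+s(m+n)\right)
\end{equation}
for a constant $A_0$. Hence, for some $c_0>0$,
\begin{equation}\label{eq:low}
|\Omega|\ge c_0k^3r^2\qquad\text{whenever } k,r\ge4A_0s.
\end{equation}
For $K\ge1$, we call $\Omega$ \emph{$K$-extremal} if $|\Omega|\le Kk^3r^2$. This is the same as $|\Omega|\ge K^{-1/4}m^{1/2}n^{3/4}$.

We use two known results.
\begin{itemize}
\item \emph{Polynomial partitioning}~\cite[Theorem 4.1]{GK2}. For a multiset of $W$ points in $\reals^d$, $d\le3$, and $D\ge1$, there is a nonzero polynomial $f$ of degree $O(D)$ such that $\reals^d\setminus Z(f)$ is a disjoint union of $O(D^d)$ open cells, each with at most $W/D^d$ of the points.
\item \emph{Joints with multiplicity} (Zhang~\cite[Section 5]{Zh}). Take $n$ lines in three-space over any field, with repetitions allowed. Let $J(z)$ count the ordered non-coplanar triples of them that pass through $z$. Then $\sum_zJ(z)^{1/2}=O(n^{3/2})$.
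\end{itemize}
The second statement also holds in projective space, since after extending the field we can choose a plane at infinity that avoids the relevant points.

\begin{lemma}\label{le:wall}
If $f\ne0$ has degree at most $D$, where $D\ge1$, then $O(nD+s(m+D^3))$ flags of $\Omega$ have their point on $Z(f)$.
\end{lemma}

\pf We may take $f$ square-free and nonconstant. A generic directional derivative $g$ of $f$ is then coprime to $f$. Consider flags $(p,\ell)$ with $p\in Z(f)$. At most $nD$ of them have $\ell\not\subset Z(f)$, and at most $nD$ have $g(p)=0$ and $\ell\not\subset Z(g)$. If $\ell\subset Z(f)$ and $g(p)\ne0$, then $\ell$ lies in the tangent plane at $p$, so there are at most $sm$ such flags. The remaining flags have $\ell\subset Z(f)\cap Z(g)$. By B\'ezout's theorem there are at most $D^2$ such lines, and by~(\ref{eq:gk}) they carry $O(s(m+D^3))$ flags.
\proofend

A \emph{reduction} of $\Omega$ over a finite field $\F$ assigns to some of the points $p$ a point $\bar p$ of $\PP^3(\F)$, and to some of the lines $\ell$ a line $\bar\ell$. We require that $\bar p\in\bar\ell$ whenever $(p,\ell)\in\Omega$ and both are defined. The \emph{lines at $p$} are the lines $\ell$ with $(p,\ell)\in\Omega$. Three lines at $p$ are \emph{preserved} if they and $p$ all have reductions, and the three reduced lines are not coplanar.

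In a uniform system, a point $p$ is \emph{good} if $\bar p$ is defined and, for every plane $\Pi\subset\PP^3(\F)$, at most $r/4$ of the lines at $p$ have a reduction that is undefined or contained in $\Pi$.

\begin{lemma}\label{le:good}
Let $\Omega$ be uniform. Suppose that a random reduction preserves each non-coplanar triple of lines at a point with probability at least $1-\eta$, where $\eta+(s+1)/r\le1/512$. Then with probability at least $1/2$, at least three quarters of the points are good.
\end{lemma}

\pf At most $(s+1)r^2$ of the $r^3$ ordered triples of lines at $p$ are coplanar. So the expected proportion of triples at $p$ that are not preserved is at most $1/512$. If $p$ is not good, this proportion is at least $1/64$. Thus $p$ fails to be good with probability at most $1/8$, and the claim follows from Markov's inequality.
\proofend

A \emph{quintuple} is a set of five flags of $\Omega$ with the same line. Two disjoint quintuples have at most one point in common. An \emph{$M$-cluster} is a set $U$ of at most $Mr$ points, together with $r^2$ pairwise disjoint quintuples whose points lie in $U$.

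\begin{proposition}\label{pr:cluster}
There is an absolute constant $C$ with the following property. Let $\Omega$ be uniform and $K$-extremal, with $k,r\ge Cs$, and put $M=\lceil CK\rceil$. Suppose that a reduction over a field with $q\le k/(CM)$ elements makes at least three quarters of the points good. Then there are at least $|\Omega|/(160Mr^2)$ disjoint $M$-clusters, in each of which all points have the same reduction.
\end{proposition}

\pf For $z\in\PP^3(\F)$, let $\Omega_z$ be the set of flags whose point is good and reduces to $z$. Put
$$\tau_z=\beta k\,(|\Omega_z|/|\Omega|)^{1/3},$$
where $\beta$ is a small absolute constant. A flag $(p,\ell)\in\Omega_z$ for which $\bar\ell$ is defined is \emph{thin} if $\ell$ carries at most $\tau_z$ flags of $\Omega_z$, and \emph{thick} otherwise. For every plane $\Pi$, at most a quarter of the flags of $\Omega_z$ have $\bar\ell$ undefined or contained in $\Pi$.

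Suppose that $\Omega_z\neq\emptyset$ and that at least half of its flags are thin. We can then choose three thin flags with non-coplanar reduced lines, one after another, in at least $(|\Omega_z|/4)^3$ ways. Each triple of lines arises at most $\tau_z^3$ times. So the multiset of reduced lines satisfies
$$J(z)\ge\left(\frac{|\Omega_z|}{4\tau_z}\right)^3=\frac{n^3}{64\beta^3}\left(\frac{|\Omega_z|}{|\Omega|}\right)^2 .$$
By Zhang's theorem, the classes of this kind hold $O(\beta^{3/2}|\Omega|)$ flags in total. We fix $\beta$ so that this is at most $|\Omega|/4$. The other classes hold at least $|\Omega|/2$ flags, and at least a quarter of these are thick. Hence there are at least $|\Omega|/8$ thick flags.

Let $n_z$ be the number of lines with a thick flag in $\Omega_z$. Then $n_z\le|\Omega_z|/\tau_z$. Also $\sum_zn_z\le(q+1)n$, because a reduced line has $q+1$ points. Put $D_z=\max\{1,(|\Omega_z|/(Mr^2))^{1/3}\}$. Using~(\ref{eq:low}) in the first estimate and extremality in the second, we get
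$$\sum_zD_z^3\le2q^3+\frac{|\Omega|}{Mr^2}\le\frac{2|\Omega|}{Mr^2},\qquad
\sum_zn_zD_z\le(q+1)n+\frac{|\Omega|}\beta\left(\frac KM\right)^{1/3}=O\left(\frac{|\Omega|}{C^{1/3}}\right).$$

For each $z$, partition the $|\Omega_z|/r$ points of $\Omega_z$ with parameter $D_z$. This gives $O(|\Omega|/(Mr^2))$ cells in all, each with at most $Mr$ points. By Lemma~\ref{le:wall}, $O(|\Omega|/C^{1/3})$ thick flags lie on the zero sets. Group the other thick flags by their class, cell and line. There are $O(\sum_zn_zD_z)$ groups. Divide each group into quintuples, leaving at most four flags unused. If $C$ is large, we obtain at least $|\Omega|/80$ disjoint quintuples.

The cells with fewer than $r^2$ quintuples hold $O(|\Omega|/M)$ of them, which is at most $|\Omega|/160$. No cell holds more than $Mr^2$. So at least $|\Omega|/(160Mr^2)$ cells are $M$-clusters.
\proofend

\section{Proof of Theorem~\ref{th:real}}\label{sec:real}

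In this section $s$ is fixed, and implied constants may depend on it. If the inequality of the theorem fails, then the set of all incidences is an $\eps^{-4}$-extremal system with $k,r>C$ (we may assume that $\eps\le1$). So it suffices to prove the following statement.
\begin{equation}\label{eq:goal}
\text{For each $K$, the quantity $\min\{k,r\}$ is bounded over all $K$-extremal systems.}
\end{equation}
We first do this for systems that have a suitable random reduction.

\begin{lemma}\label{le:tri}
For each $K$ there is $\eta=\eta(K)>0$ such that no uniform $K$-extremal system with $k,r\ge1/\eta$ has a random reduction, over fields with at most $\eta k$ elements, with both of the following properties.
\begin{itemize}
\item[(i)] Each non-coplanar triple of lines at a point is preserved with probability at least $1-\eta$.
\item[(ii)] Any two distinct points have defined and equal reductions with probability at most $\eta$.
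\end{itemize}
\end{lemma}

\pf A \emph{proper triangle} is a non-collinear triple of points, every two of which have flags on a common line. It is determined by one vertex, two lines at that vertex, and a third line in their plane. So there are at most $mr^2s=sr|\Omega|$ proper triangles. By (ii), the expected number of them whose vertices have the same reduction is at most $\eta sr|\Omega|$.

If $\eta$ is small, then by Lemma~\ref{le:good} the conclusion of Proposition~\ref{pr:cluster} holds with probability at least $1/2$. In each cluster, take three points from every quintuple and join them in pairs. This gives a graph on at most $Mr$ vertices made of $r^2$ edge-disjoint triangles. By the triangle removal lemma~\cite{RS}, the graph contains at least $\delta r^3$ triangles, where $\delta=\delta(M)>0$. The quintuples on one line are disjoint, so only the $r^2$ original triangles have collinear vertices. For large $r$, each cluster therefore contains at least $\delta r^3/2$ proper triangles.

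Thus the expectation above is at least $\delta r|\Omega|/(640M)$. This is a contradiction when $\eta$ is small enough.
\proofend

\paragraph{Nested subsystems.}
Fix a system $\Omega$ and a generic projection to a plane. Order the flags with a given line by the position of their points. Order the flags with a given point by the slopes of their projected lines. Two flags are \emph{neighbors} if they are consecutive in one of these orders, so a flag has at most four neighbors. The \emph{boundary} of a partition of $\Omega$ is the number of pairs of neighbors that it separates.

\begin{lemma}\label{le:cut}
Let $\Omega$ be $K$-extremal, with $k,r\ge4A_0s$, and let $1\le t\le\min\{k,r\}$. Then $\Omega$ has a partition with parts of size at most $Kt^5$ and boundary $O(|\Omega|/t)$.
\end{lemma}

\pf Put $D=k/t$ and $E=r/t$. By~(\ref{eq:low}), each of $nD$, $mE$ and $D^3E^2$ is $O(|\Omega|/t)$.

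Partition the points with parameter $D$, counting each point once for each of its flags. By Lemma~\ref{le:wall}, $O(|\Omega|/t)$ flags lie on the zero set, and we make each of them a part by itself. Among the other flags, $O(nD)$ pairs of neighbors lie in different cells. Let a cell $\tau$ contain flags with $m_\tau$ points and $n_\tau$ lines. Then $\sum_\tau n_\tau=O(nD)$.

Now treat each cell $\tau$ separately. Represent a projected line $y=ax+b$ by the dual point $(a,b)$, counted once for each of its flags in $\tau$. The lines at a point $p$ are represented by points on the dual line of $p$, in the order fixed above. Partition the dual plane with parameter $E$. Each new cell receives at most $|\Omega|/(D^3E^2)\le Kt^5$ flags, which form one part. Flags whose dual point is on the new zero set become parts by themselves.

If the dual line of $p$ is not contained in this zero set, then $p$ accounts for $O(E)$ single flags and $O(E)$ separated pairs of neighbors at $p$. There are $O(E)$ other points $p$. Since two points share at most one line, they have at most $n_\tau+O(E^2)$ flags. Flags in $\tau$ with the same line have the same dual point. So this step adds $O(m_\tau E+n_\tau+E^2)$ to the boundary. The sum over the $O(D^3)$ cells is $O(|\Omega|/t)$.
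\proofend

\begin{lemma}\label{le:chain}
There is a constant $B$ with the following property. Let $\Omega$ be as in Lemma~\ref{le:cut}. Let $1\le t_0<\dots<t_h\le\min\{k,r\}$ satisfy $t_{i+1}\ge2t_i$, and let $\theta_0,\dots,\theta_h>0$ have sum less than $1/B$. Then there are systems $Q_0\subseteq\dots\subseteq Q_h\subseteq\Omega$ such that $|Q_i|\le Kt_i^5$, and every point and line of $Q_i$ occurs in at least $\theta_it_i$ flags of $Q_i$.
\end{lemma}

\pf Let $\mathcal D_i$ be the common refinement of the partitions given by Lemma~\ref{le:cut} for $t_i,\dots,t_h$. Boundaries are subadditive, so $\mathcal D_i$ has boundary $O(|\Omega|/t_i)$. A \emph{piece} of $\mathcal D_i$ is a nonempty set consisting of all flags in one part that have a given point, or a given line. The number of pieces is at most $m+n$ plus the boundary, hence at most $B|\Omega|/t_i$ for a suitable $B$.

As long as some piece of some $\mathcal D_i$ has a positive number of surviving flags that is less than $\theta_it_i$, delete these flags. Each piece is treated at most once, so fewer than $|\Omega|$ flags are deleted. Choose a surviving flag, and let $Q_i$ consist of the survivors in its part of $\mathcal D_i$.
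\proofend

\paragraph{Ruler constructions.}
For a set $X\subset\reals^3$, put $X^{(0)}=X$. Obtain $X^{(j+1)}$ from $X^{(j)}$ by adding every point that lies on two distinct lines spanned by $X^{(j)}$.

\begin{lemma}\label{le:ruler}
There is a constant $c_1>0$ such that the following holds when $t$ is large in terms of $K$. Let $Q$ be a system with $|Q|\le Kt^5$, in which every point and line occurs in at least $\Delta\ge t^{0.99}$ flags, where $\Delta\le t$. Let $X$ be a set of at least $t^{3.5}$ points of $Q$. Then for some $j=O(\log\log t)$, the set $X^{(j)}$ contains at least $c_1\Delta^4$ points of $Q$.
\end{lemma}

\pf The system $Q$ has at most $Kt^{4.01}$ points and at most $Kt^{4.01}$ lines. Let $Y$ be the set of its lines that have at least two flags with points in $X$. There are at least $|X|\Delta\ge t^{4.49}$ flags with points in $X$, and all but $Kt^{4.01}$ of them have their line in $Y$. Apply~(\ref{eq:gk}) to these flags. The linear terms are negligible, so
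$$|X|\Delta=O(|X|^{1/2}|Y|^{3/4}),\qquad\text{that is,}\qquad |X|^{2/3}\Delta^{4/3}=O(|Y|).$$
In particular $|Y|\Delta\ge t^{4.6}$. Let $X'$ be the set of points that have at least two flags with lines in $Y$. Then $X'\subseteq X^{(1)}$, and the same argument gives $|Y|\Delta=O(|X'|^{1/2}|Y|^{3/4})$. Therefore $|X'|\ge c|X|^{1/3}\Delta^{8/3}$ for a constant $0<c\le1$. With $c'=c^{3/2}$ this reads
$$\frac{|X'|}{c'\Delta^4}\ge\left(\frac{|X|}{c'\Delta^4}\right)^{1/3}.$$
Replace $X$ by $X\cup X'$ and repeat. The ratio on the right starts above $t^{-4}$, so it is at least $1/2$ after $O(\log\log t)$ rounds.
\proofend

The \emph{size} $\|f\|$ of an integer polynomial is the largest of $1$, its degree, and the logarithm of the sum of the absolute values of its coefficients.

\begin{lemma}\label{le:hom}
Let $\mathfrak a$ be a prime ideal of $\Z[X_1,\dots,X_N]$ with $\mathfrak a\cap\Z=0$. There are constants $d$ and $C_{\mathfrak a}$ with the following property. For every $x\ge C_{\mathfrak a}$ there is a random homomorphism $\varphi$ from $\Z[X_1,\dots,X_N]/\mathfrak a$ to a field with at most $(2x)^d$ elements, such that
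$$\Pr[\varphi(f)=0]\le C_{\mathfrak a}\|f\|/x\qquad\text{for every }f\notin\mathfrak a.$$
\end{lemma}

\pf Let $F$ be the fraction field of the quotient ring. Choose a transcendence basis $u=(u_1,\dots,u_e)$ of $F$ over $\Q$, and a basis of $F$ over $\Q(u)$. Let $d$ be the size of the latter. Multiplication by $X_i$ is given by a matrix $M_i/g$, where $g\ne0$ and the entries of $M_i$ are in $\Z[u]$. These matrices commute. The matrix $f(M/g)$ is zero if $f\in\mathfrak a$, and invertible otherwise. So for $f\notin\mathfrak a$,
$$R_f=\det\left(g^{\deg f}f(M/g)\right)$$
is a nonzero element of $\Z[u]$, of size $O_{\mathfrak a}(\|f\|)$.

Choose uniformly a prime $\varpi\in(x,2x]$ and then a point $u^0\in\F_\varpi^e$. A nonzero $R\in\Z[u]$ vanishes at $u^0$ with probability $O(\|R\|/x)$. Indeed, a fixed nonzero coefficient of $R$ has at most $\|R\|/\log x$ prime factors above $x$, and for the other primes we apply the Schwartz--Zippel lemma. Condition on the event $g(u^0)\ne0$, which has probability at least $1/2$.

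The matrices $M_i(u^0)/g(u^0)$ make $\F_\varpi^d$ a module over the quotient ring. A simple submodule is isomorphic to a residue field of this ring, with at most $\varpi^d$ elements. Let $\varphi$ be the map to that field. If $\varphi(f)=0$, then $f$ annihilates the submodule, and so $R_f(u^0)=0$.
\proofend

\noindent{\bf Proof of~(\ref{eq:goal}).}
Suppose that $\Omega^1,\Omega^2,\dots$ are $K$-extremal systems with $\min\{k,r\}\to\infty$.

\emph{Parameters.} Let $t_0$ be a large constant, depending on $K$, and put $t_{i+1}=t_i^{1.1}$. For $a\ge1$ put
$$\vartheta_a=2^{-a-2}/B,\qquad K_a=C_1K^4\vartheta_a^{-20},$$
where $C_1$ is a large constant. Choose indices $i_1<i_2<\cdots$ so large that
\begin{equation}\label{eq:target}
t_{i_a}^{-0.01}\le\vartheta_a\qquad\text{and}\qquad 1/\log t_{i_a}\le\eta(K_a),
\end{equation}
with $\eta(\cdot)$ as in Lemma~\ref{le:tri}. Put $\theta_{i_a}=\vartheta_a$, and $\theta_i=t_i^{-0.01}$ for all other $i$. Then $\sum_i\theta_i<1/B$.

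\emph{The seed.} Apply Lemma~\ref{le:chain} to $\Omega^\nu$, with $h$ as large as possible. Thus $h\to\infty$ as $\nu\to\infty$. Let $S$ be the set of points of $Q_0$. It has at most $Kt_0^5$ elements, and by~(\ref{eq:low}) it has at least $t_0^{3.5}$. Since
$$c_1(\theta_it_i)^4\ge c_1t_i^{3.96}\ge t_i^{3.85}=t_{i+1}^{3.5},$$
we can apply Lemma~\ref{le:ruler} to $Q_0,Q_1,\dots$ in turn. As $i=O(\log\log t_i)$, we find that $S^{(j)}$ contains at least $c_1(\theta_it_i)^4$ points of $Q_i$, for some $j=O((\log\log t_i)^2)$.

List the coordinates of the points of $S$, with repetitions if needed, as a vector $\xi^\nu\in\reals^N$, where $N$ does not depend on $\nu$. Pass to a subsequence along which every $f\in\Z[X_1,\dots,X_N]$ vanishes at $\xi^\nu$ either for all large $\nu$ or for no large $\nu$. The polynomials of the first kind form a prime ideal $\mathfrak a$ with $\mathfrak a\cap\Z=0$. Let $d$ and $C_{\mathfrak a}$ be given by Lemma~\ref{le:hom}. We now take $a$ large in terms of $\mathfrak a$, and then $\nu$ large in terms of $a$. Write $t=t_{i_a}$, $\vartheta=\vartheta_a$ and $Q=Q_{i_a}$.

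\emph{A uniform subsystem.} Let $X$ be the set of points of $Q$ in $S^{(j)}$, so that $|X|\ge c_1(\vartheta t)^4$. The system $Q$ has at most $Kt^4/\vartheta$ lines. Hence at most this many flags with points in $X$ lie on lines that are not spanned by $X$. It follows that at least half of the points of $X$ have at least $\vartheta t/2$ flags on lines spanned by $X$. Keep exactly $\lceil\vartheta t/2\rceil$ such flags at each of these points. The result is a uniform system $\Omega'$ with
$$|\Omega'|\le Kt^5,\qquad r\ge\vartheta t/2,\qquad k\ge c_1\vartheta^6t/(4K).$$
So $\Omega'$ is $K_a$-extremal, and $k,r\ge t^{0.9}$.

\emph{Coordinates.} Each point of $S^{(j)}$ has homogeneous coordinates $\mathbf f(\xi^\nu)$, where $\mathbf f$ is a vector of four integer polynomials of size at most $\sigma=2\cdot4^j=t^{o(1)}$. This follows by induction on $j$. Indeed, if two distinct lines $\langle\mathbf u_1,\mathbf u_2\rangle$ and $\langle\mathbf u_3,\mathbf u_4\rangle$ meet, then their common point is
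$$\det(\mathbf u_2,\mathbf u_3,\mathbf u_4,\mathbf e)\,\mathbf u_1-\det(\mathbf u_1,\mathbf u_3,\mathbf u_4,\mathbf e)\,\mathbf u_2,$$
where $\mathbf e$ is any standard basis vector outside their span. One round therefore turns a bound $\sigma'$ on the sizes into $4\sigma'+3$.

Fix such a vector $\mathbf f_p$ for each $p\in X$. Every minor formed from these vectors has size at most $10\sigma$, and there are finitely many polynomials of this size. Since $\nu$ is large, such a minor vanishes at $\xi^\nu$ if and only if it belongs to $\mathfrak a$.

\emph{The reduction.} Let $\varphi$ be given by Lemma~\ref{le:hom} with $x=t^{1/(2d)}/2$. Its field has at most $t^{1/2}$ elements. Define $\bar p=[\varphi(\mathbf f_p)]$ whenever this vector is nonzero. For each line $\ell$ of $\Omega'$ fix two points of $X$ on it, and let $\bar\ell$ be the line through their reductions if these are defined and distinct. The $3\times3$ minors of a collinear triple belong to $\mathfrak a$, so this is a reduction of $\Omega'$.

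Two distinct points have distinct reductions unless $\varphi$ annihilates one fixed $2\times2$ minor outside $\mathfrak a$. Three non-coplanar lines at $p$ are preserved unless $\varphi$ annihilates one of four fixed minors outside $\mathfrak a$. These are a $2\times2$ minor for each line, and the determinant of $p$ and one further chosen point on each line. Each failure thus has probability $O(C_{\mathfrak a}\sigma/x)$, which is at most $1/\log t$ when $a$ is large. By~(\ref{eq:target}), this contradicts Lemma~\ref{le:tri}.
\proofend

\section{Proof of Theorem~\ref{th:int}}\label{sec:int}

For $v\in\Z^3$, let $\gcd(v)$ be the greatest common divisor of its coordinates. A \emph{$D$-curve} is an algebraic subset of $\C^3$, of dimension at most one, that is defined by polynomials of degree at most $D$. We begin with two lemmas.

\begin{lemma}\label{le:gcd}
Let $\eps>0$, let $\Lambda$ be an integer that is large in terms of $\eps$, and let $H\ge\Lambda^4$. Let $U$ be a set of at most $u$ points in $\Z^3\cap[-H,H]^3$, with at most $u/\Lambda^8$ points on any $2\Lambda^2$-curve. Then there is a set of at most $\Lambda^{10}H^\eps$ integers that contains $\gcd(a-b)$ for all but at most $u^2/\Lambda$ unordered pairs of distinct points $a,b\in U$.
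\end{lemma}

\pf Let $G$ be any graph on $U$ with more than $u^2/\Lambda$ edges. We will find at least $u^2/(2\Lambda^9)$ edges on which $\gcd(a-b)$ takes $O_\eps(H^\eps)$ values. Starting from the complete graph and repeatedly removing such edges then proves the lemma.

Write $e(\cdot)$ for the number of edges inside a set. Choose a nonempty $U'\subseteq U$ that maximizes $e(U')/|U'|^{7/4}$. The maximum is at least $u^{1/4}/\Lambda$. Hence
$$|U'|\ge u/\Lambda^4,\qquad e(U')\ge|U'|^2/\Lambda\ge u^2/\Lambda^9.$$

By a \emph{class} we mean a residue class $c$ of $\Z^3$ modulo a prime power $\varpi^j$, $j\ge1$, that contains at least two points of $U'$. We attach four numbers to it.
\begin{itemize}
\item Its weight is $w_c=\log\varpi$.
\item The proportion of the points of $U'$ that lie in $c$ is $\mu_c$.
\item The proportion of the edges inside $U'$ that lie in $c$ is $e_c$.
\item The probability that two independent uniform points of $U'$ are distinct and lie in $c$ is $\nu_c$.
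\end{itemize}
For distinct $a,b\in U'$ we have $\log\gcd(a-b)=\sum_{c\ni a,b}w_c$. Moreover,
\begin{equation}\label{eq:class}
e_c\le\mu_c^{7/4},\qquad e_c\le\Lambda\nu_c,\qquad \mu_c^2\le2\nu_c,\qquad\sum_cw_c\nu_c\le\log(2H),
\end{equation}
where the first inequality comes from the choice of $U'$.

We claim that for every integer $2\le t\le\Lambda^4$,
\begin{equation}\label{eq:det}
\sum_{\mu_c\le1/t}w_c\nu_c=O\left(t^{-1/2}\log H\right).
\end{equation}
Put $D=\lceil\sqrt{2t}\,\rceil\le2\Lambda^2$. To each point assign the row of values of all monomials of degree at most $D$. The rows of the points of a surface span a space of dimension at least $\binom{D+2}2>t$. So the points whose rows lie in the span of fewer than $t$ given rows form a $D$-curve, which contains at most $|U'|/t$ points of $U'$.

Sample $t$ independent uniform points of $U'$, and let $y_c$ be the number of them in $c$. If their rows are linearly independent, choose a nonzero $t\times t$ minor. Its logarithmic absolute value is $O(tD\log H)$. Fix a prime $\varpi$. Working from the last row upwards, subtract from each row the earlier row whose point is $\varpi$-adically closest to its own. This shows that $\varpi$ divides the minor at least $\sum(y_c-1)_+$ times, where the sum is over the classes modulo powers of $\varpi$. Hence
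$$\sum_cw_c(y_c-1)_+=O(tD\log H)\qquad\text{whenever the rows are independent.}$$
If $\mu_c\le1/t$, the probability that $y_c=2$ and the rows are independent is at least
$$\binom t2\nu_c(1-2/t)^{t-2}\ge e^{-2}\binom t2\nu_c .$$
To see this, reveal the two points in $c$ first, and then ask each further point to avoid both $c$ and the current $D$-curve. Taking expectations gives~(\ref{eq:det}).

Let $t_0$ be an integer that is large in terms of $\eps$. Call a class \emph{light} if $\mu_c\le1/t_0$, and \emph{heavy} otherwise. When $1/(2t)<\mu_c\le1/t$, (\ref{eq:class}) gives $e_c=O(t^{1/4}\nu_c)$. When $\mu_c\le\Lambda^{-4}$ we use $e_c\le\Lambda\nu_c$. Summing~(\ref{eq:det}) over dyadic ranges yields
$$\sum_{c\text{ light}}w_ce_c=O\left((t_0^{-1/4}+\Lambda^{-1})\log H\right)\le\tfrac{\eps}{4}\log H.$$
So for at least half of the edges inside $U'$, the factor of $\gcd(a-b)$ that comes from light classes is at most $H^{\eps/2}$.

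The remaining factor divides the integer $\exp(\sum_{c\text{ heavy}}w_c)$. By~(\ref{eq:class}), this integer is at most $(2H)^{2t_0^2}$, so it has $O_\eps(H^{\eps/2})$ divisors. This gives the required edges.
\proofend

\begin{lemma}\label{le:curve}
Consider pairwise disjoint quintuples of a system, whose points lie in a set $U$ of size at most $u$. Let $Z$ be a union of $J$ sets that are $D$-curves, where $D\ge2$. Then at most $J^3D^9su$ of the quintuples have three points on $Z$.
\end{lemma}

\pf Fix three of the curves. The collinear triples $(a,b,c)$ in their product form an algebraic subset of $\C^9$. By B\'ezout's inequality, the degrees of its irreducible components add up to at most $D^9$. It suffices to show that each component $\Gamma$ accounts for at most $su\deg\Gamma$ quintuples.

A triple of distinct points belongs to at most one quintuple, so the case $\dim\Gamma=0$ is clear. If $\dim\Gamma=1$, some coordinate is nonconstant on $\Gamma$, so $\Gamma$ contains at most $u\deg\Gamma$ triples from $U$.

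Now let $\dim\Gamma\ge2$. We may assume that a generic triple in $\Gamma$ has distinct points. We show that all triples lie in one plane. Such a plane contains at most $s$ lines of the system, each with at most $u$ quintuples.

Let $C_1,C_2,C_3$ be the closures of the three projections of $\Gamma$. Suppose first that one point of a generic triple can move while the other two stay fixed. Then the corresponding $C_i$ is the line through those two, and it contains all the triples.

Otherwise the $C_i$ are irreducible curves, and any two of $a,b,c$ serve as local coordinates near a generic point of $\Gamma$. Fix $c$ and differentiate the relation $b-c=\lambda(a-c)$. This shows that the tangent lines $T_a$ and $T_b$ are coplanar for generic $(a,b)\in C_1\times C_2$. So the projection of $C_2$ from $T_a$ has zero derivative, and $C_2$ lies in a plane containing $T_a$. If $C_2$ is not a line, this plane does not depend on $a$, and so it also contains $C_1$. The same argument applies if $C_1$ is not a line. If both are lines, they are coplanar. In all cases, a plane containing $C_1\cup C_2$ contains every triple.
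\proofend

We also use the following standard facts about finite subsets of an abelian group; see~\cite[Chapters 2 and 6]{TV}.
\begin{itemize}
\item \emph{Ruzsa's triangle inequality:} $|X-Z|\,|Y|\le|X-Y|\,|Y-Z|$.
\item \emph{Ruzsa's covering lemma:} $X$ is covered by at most $|X-Y|/|Y|$ translates of $Y-Y$.
\item \emph{The Pl\"unnecke--Ruzsa inequality:} if $|X-X|\le K|X|$, then $|X+X-X-X|\le K^4|X|$.
\item \emph{The Balog--Szemer\'edi--Gowers theorem:} suppose that $|X|,|Y|\le Kr$, and that some $r^2/K$ pairs in $X\times Y$ have at most $Kr$ distinct sums, where $K\ge2$. Then some $Y'\subseteq Y$ satisfies $|Y'|\ge K^{-O(1)}r$ and $|Y'-Y'|\le K^{O(1)}r$.
\end{itemize}

\noindent{\bf Proof of Theorem~\ref{th:int}.}
We may assume that $A\ge1$. Suppose that the theorem fails. Then there is a sequence of counterexamples with $N=|L|\to\infty$, with $s=N^{o(1)}$, and with $I(P,L)\ge|P|^{1/2}N^{3/4-o(1)}$. We write $X\lessapprox Y$ for $X\le N^{o(1)}Y$. All such bounds below are uniform over the primes and clusters considered.

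\emph{Step 1: clusters.} Discard the lines with fewer than two points. The remaining incidences form a $K$-extremal system with $K\lessapprox1$ and $k,r\ge N^{\gamma/2-o(1)}$. At least half of the flags are at points with at least $r/2$ flags. By~(\ref{eq:gk}), these points make up a proportion at least $c/\sqrt K$ of all points, for a constant $c>0$. Keep exactly $\lceil r/2\rceil$ flags at each of them. We obtain a uniform system $\Omega$ that still satisfies $K\lessapprox1$ and $k,r\ge N^{\gamma/2-o(1)}$.

For each line $\ell$ fix a primitive integer direction vector $v_\ell$. Let $V_p$ be the set of the $r$ vectors $v_\ell$ of the lines at $p$. We identify the elements of $V_p$ with the flags at $p$.

Put $x=N^{\gamma/4}$, and reduce the points and direction vectors modulo a uniformly random prime in $(x,2x]$. A nonzero determinant of three direction vectors has size $N^{O(1)}$, so it has $O(1)$ prime factors above $x$. Thus Lemma~\ref{le:good} applies. By Proposition~\ref{pr:cluster}, there is $M\lessapprox1$ such that at least half of the primes give $\gtrapprox|\Omega|/r^2$ disjoint $M$-clusters, each contained in one residue class.

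\emph{Step 2: additive structure in a cluster.} Let $U$ be a cluster, and put $u=Mr$. Let $\eps\to0$ slowly, and choose an integer $\Lambda\lessapprox1$ that is at least $4M^2$ and is large enough for Lemma~\ref{le:gcd}.

As long as some $2\Lambda^2$-curve contains more than $u/\Lambda^8$ remaining points of $U$, remove these points. At most $\Lambda^8$ curves are used. By Lemma~\ref{le:curve}, $\lessapprox r$ quintuples contain three removed points. Apply Lemma~\ref{le:gcd} to the remaining points, with $H=N^A$. Its exceptional pairs lie in at most $r^2/4$ quintuples. So at least $r^2/2$ quintuples contain three points $a,b,c$ for which $\gcd(b-a)$ and $\gcd(c-a)$ lie in a fixed set of size $\lessapprox1$.

By the pigeonhole principle, there are distinct nonzero integers $g,g'$ such that $\gtrapprox r^2$ quintuples contain points with
$$b=a+gv_\ell,\qquad c=a+g'v_\ell,$$
where $\ell$ is the line of the quintuple. For these points, $c=(1-\lambda)a+\lambda b$ with $\lambda=g'/g\notin\{0,1\}$. Regard the pairs $(a,b)$, one from each such quintuple, as the edges of a bipartite graph between two copies of $U$.

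Delete the vertices $b$ of less than half the average degree. The Balog--Szemer\'edi--Gowers theorem then gives a set $U_2$ of $\gtrapprox r$ remaining vertices $b$ with $|U_2-U_2|\lessapprox r$. Put $W=U_2-U_2$. Then $W=-W$ and $|W-W|\lessapprox r$. Keep only the edges ending in $U_2$, of which there are $\gtrapprox r^2$, and delete the vertices $a$ of less than half the average degree.

For each remaining $a$, the set of the points $(1-\lambda)a+\lambda b$, with $b$ adjacent to $a$, is a subset of $U$ of size $\gtrapprox r$. A maximal disjoint family of these sets has $\lessapprox1$ members. So the remaining vertices $a$ are covered by $\lessapprox1$ translates of $\frac\lambda{1-\lambda}W$. Keep the translate that carries the most edges.

We are left with $\gtrapprox r^2$ edges. For a vertex $p$ on either side, let $D_p\subseteq V_p$ be the set of direction vectors of its edges. Since $v_\ell=(b-a)/g$,
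\begin{equation}\label{eq:dilate}
\text{every $D_p$ lies in a translate of a nonzero rational dilate of $W$.}
\end{equation}
We regard an edge $(a,b)$ on $\ell$ as a \emph{link} between the flags $(a,\ell)$ and $(b,\ell)$. For each prime, a flag is in at most one link.

Enlarge $\Lambda$, keeping $\Lambda\lessapprox1$ and $\Lambda\to\infty$. We may then assume that $|W-W|\le\Lambda r$ for every cluster, and that the total number of links, over all primes and clusters, is at least $x|\Omega|/\Lambda^3$.

\emph{Step 3: blocks.} For each point $p$, repeatedly remove from $V_p$ a subset $X$ with
$$|X|\ge r/\Lambda^9,\qquad|X-X|\le\Lambda r,$$
until there is no such subset left. Call the removed sets \emph{blocks}. There are at most $\Lambda^9$ blocks at $p$, and they do not depend on a prime. Blocks at different points are regarded as different.

By~(\ref{eq:dilate}), each set $D_p$ has fewer than $r/\Lambda^9$ elements outside the blocks. Fewer than $r/\Lambda^9$ of its elements lie in blocks $X$ with $|X\cap D_p|<r/\Lambda^{18}$. Discard every link that uses an element of either kind. There are at most $x$ primes, so at most $4x|\Omega|/\Lambda^9$ links are discarded.

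Suppose that a remaining link joins a block $X$ at $a$ to a block $X'$ at $b$. Put $Y=X\cap D_a$ and $Y'=X'\cap D_b$. By~(\ref{eq:dilate}), $|Y-\mu Y'|\le\Lambda r$ for some $\mu\ne0$. Two applications of the triangle inequality give
\begin{equation}\label{eq:close}
|X-\mu X'|\le\frac{|X-Y|\,|Y-\mu Y'|\,|Y'-X'|}{|Y|\,|Y'|}\le\Lambda^{39}r.
\end{equation}

Two distinct points are congruent modulo only $O(1)$ of our primes. So the remaining links define a simple graph on the flags, with at least $x|\Omega|/\Lambda^4$ edges and maximum degree at most $x$. Repeatedly delete any flag of degree less than $x/(4\Lambda^4)$, and all the flags of any block that has fewer than $r/(4\Lambda^{13})$ flags left. There are at most $m\Lambda^9$ blocks, so this removes at most half of the edges. In the surviving graph, each flag has $\gtrapprox x$ neighbors, and each block that occurs has $\gtrapprox r$ flags.

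\emph{Step 4: a rich plane.} Call two blocks adjacent if they contain adjacent surviving flags. Fix a surviving block $X_0$, and let $\mathcal B_i$ be the set of blocks within distance $i$ of it. Put $R=\lceil32/\gamma\rceil$. There are at most $N^3$ blocks, so
$$|\mathcal B_{i+1}|\le N^{3/R}|\mathcal B_i|\qquad\text{for some }i<R.$$

By~(\ref{eq:close}) and the triangle inequality, each $X\in\mathcal B_{i+1}$ satisfies $|X-\mu_XX_0|\lessapprox r$ for some $\mu_X\ne0$. By the covering lemma, we can divide $X$ into $\lessapprox1$ parts, each contained in a translate of $\mu_X(X_0-X_0)$. Call a flag in $X$ \emph{isolated} if its part has fewer than $rN^{-4/R}$ elements. The number of isolated flags is at most $|\mathcal B_i|\,rN^{-1/R+o(1)}$, and each of them has at most $x$ neighbors.

The blocks of $\mathcal B_i$ contain $\gtrapprox|\mathcal B_i|r$ surviving flags. Each has $\gtrapprox x$ neighbors, all in blocks of $\mathcal B_{i+1}$. By double counting, some flag $(a,\ell)$ has $\gtrapprox x$ neighbors $(b,\ell)$ that are not isolated.

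For each such $b$, there are at least $rN^{-4/R}/2$ lines $\ell'\ne\ell$ at $b$ for which $v_{\ell'}-v_\ell$ is a multiple of some vector
$$w\in X_0+X_0-X_0-X_0 .$$
Such a line $\ell'$ lies in the plane through $\ell$ that is parallel to $w$. By the Pl\"unnecke--Ruzsa inequality there are $\lessapprox r$ choices of $w$, and different points $b$ give different lines $\ell'$. So one plane contains
$$\gtrapprox xN^{-4/R}\ge N^{\gamma/8}$$
lines of $L$. This contradicts $s=N^{o(1)}$.
\proofend

\section{Discussion and open questions}

Theorem~\ref{th:real} shows that a configuration within a constant factor of the Guth--Katz bound must contain arbitrarily many coplanar lines once $k$ and $r$ are large. Theorem~\ref{th:int} shows that integer points of polynomial size cannot even attain the Guth--Katz exponent without polynomially many coplanar lines. Several problems remain.
\begin{enumerate}
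\item The most important one is to remove the arithmetic hypothesis from Theorem~\ref{th:int}.
\begin{question}
For fixed $s$ and $\gamma$, is there $\delta>0$ such that $I(P,L)=O(m^{1/2}n^{3/4-\delta})$ for all real configurations with $n^{1/2+\gamma}\le m\le n^{3/2-\gamma}$?
\end{question}
When the constant $K$ is replaced by $n^{o(1)}$, the seed of Section~\ref{sec:real} is no longer bounded, and we lose control of the ring that it generates. We would also need a substitute for Lemma~\ref{le:gcd} over that ring.
\item Does Theorem~\ref{th:real} hold for all $s=o(\sqrt n)$? The grid examples show that this would be the exact threshold.
\item The correct exponent for $s=O(1)$ is unknown, even for integer points of polynomial size. For $m=n$, it lies between the value $7/6$ of~\cite{SZ} and, in the integer case, the value $5/4-\delta$ of Theorem~\ref{th:int}.
\end{enumerate}

\end{document}
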